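# The sharp order in Singer's homogeneity theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Singer proved that a Riemannian $n$-manifold is locally homogeneous if its curvature tensor and sufficiently many covariant derivatives look the same at all points. We show that for $n\ge4$ the number of derivatives needed is exactly $\max\{2,n-3\}$. In particular, one derivative does not suffice, which answers a question of Gilkey. For $n\geq5$, extremal examples exist on the torus. The construction also disproves, in every dimension $n\ge4$, Gromov's conjecture that curvature homogeneous metrics on a compact manifold have finite-dimensional moduli.

## 1. Introduction

All manifolds are connected and Riemannian. A manifold $M$ is *$k$-curvature homogeneous* if for all $p,q\in M$ some linear isometry $T_pM\to T_qM$ preserves $R,\nabla R,\dots,\nabla^kR$. Let $k(n)$ be the least $k$ such that every $k$-curvature homogeneous $n$-manifold is locally homogeneous.

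### Previous results

*Upper bounds.* Singer [Si] proved $k(n)\le n(n-1)/2$, and Gromov [Gr] gave a bound of about $3n/2$. Singer's argument and the subgroup chain lengths in [BLS] give $k(n)\le n+\lfloor n/4\rfloor-1$.

*Lower bounds.* Examples of Sekigawa [Se1] and Takagi [Ta] show that $k(n)\ge1$ for $n\ge3$. To our knowledge, no better lower bound was known in any dimension. Gilkey asked whether one derivative always suffices [BMMT, Question 3.8]. Counterexamples were known for indefinite metrics [GN]. Meusers [Me] found Riemannian solvable groups with arbitrarily large Singer invariant (defined in §2), but these are homogeneous.

*Low dimensions.* Clearly $k(2)=0$, and $k(3)=1$ by [Se2]. Sekigawa, Suga and Vanhecke proved $k(4)\le2$ in [SSV1] and asserted $k(4)=1$ in [SSV2].

*Compact manifolds.* Gromov conjectured that on a compact manifold, the isometry classes of $0$-curvature homogeneous metrics with a given curvature tensor form a finite-dimensional space; see [Tr, TV]. According to [BFZ], the only known compact inhomogeneous examples, even for $k=0$, were the isoparametric hypersurfaces of [FKM].

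### New results

**Theorem A.** *For every $n\ge4$, $\;k(n)=\max\{2,\,n-3\}$.*

**Theorem B.** *For each $n\ge4$ there is a homogeneous $n$-manifold $M_0$ with the following property. Let $M$ be the torus $T^n$, or any $T^{n-1}$-bundle over the circle with monodromy in $SL_{n-1}(\mathbb Z)$. For every $d$, there is a smooth $d$-parameter family of real-analytic metrics on $M$ such that:*

1. *at every point, each metric has the same $R,\nabla R,\dots,\nabla^{n-4}R$ as $M_0$, up to a linear isometry;*
2. *none of the metrics is locally homogeneous;*
3. *no two of them are isometric, even locally.*

Theorem B disproves Gromov's conjecture. The proofs also give the following.

**Corollary C.** *For $n\ge6$, the largest Singer invariant of a locally homogeneous $n$-manifold is $n-4$.*

The value $k(4)=2$ contradicts the assertion of [SSV2], which is repeated in [BMMT]. We do not locate the gap in that paper. Our counterexample is explicit and is verified directly in §5. Nothing below depends on [SSV1] or [SSV2].

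### Method

The construction resembles one of del Barco and Moroianu [BM]. They work in the invariant frame of a nilpotent Lie group and weight two orthogonal subspaces differently. They then exploit skew-symmetric maps that *fail to extend to skew-symmetric derivations*. This failure gives Killing tensors that do not come from isometries.

Here a similar failure gives symmetries of curvature that do not come from isometries. From a symmetric map with two eigenvalues, we build a solvable group and a skew-symmetric map $Y$. The map $Y$ annihilates many derivatives of the curvature but is not a derivation. Twisting the structure equations by $u(t)Y$ then hides an arbitrary function $u$ until order $n-3$.

The upper bound rests on Lemma 6.2: in Singer's chain of stabilizers, the semisimple part must shrink at every step except possibly the last.

## 2. Conventions

A local orthonormal frame identifies tensor fields with functions valued in the tensor algebra of $V=\mathbb R^n$. The Lie algebra $\mathfrak{so}(V)$ acts on tensors by skew-symmetric operators. We write $(x\wedge y)z=\langle y,z\rangle x-\langle x,z\rangle y$.

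Put $T_j=\nabla^jR$, with the newest derivative in the first slot, and let $\iota_X$ insert $X$ in the first slot. Let $\omega$ be the $\mathfrak{so}(V)$-valued connection form. If $T_j$ has constant components, then
$$\iota_XT_{j+1}=\omega(X)\,T_j. \tag{1}$$

A manifold is $k$-curvature homogeneous exactly when it has local frames, called *adapted*, in which $T_0,\dots,T_k$ are constant. In that case put
$$\mathfrak g_{-1}=\mathfrak{so}(V),\qquad \mathfrak g_d=\{B\in\mathfrak{so}(V): BT_0=\dots=BT_d=0\}\quad(0\le d\le k).$$

**Singer's theorem** ([Si]; local form in [NT]). *If $M$ is $k$-curvature homogeneous and $\mathfrak g_{k-1}=\mathfrak g_k$, then $M$ is locally homogeneous.*

The *Singer invariant* of a locally homogeneous space is the least $d\ge0$ with $\mathfrak g_d=\mathfrak g_{d+1}$.

## 3. Twisting by a non-derivation

Let $m=n-1\ge3$ and $V=\mathbb Re_0\oplus\mathbb R^m$. Fix $\kappa_1,\dots,\kappa_{m-2}>0$ and define endomorphisms of $\mathbb R^m$ by
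$$S=I-m\,e_1e_1^{T},\qquad J_i=e_{i+1}\wedge e_i,\qquad A_0=\sum_{i=1}^{m-2}\kappa_iJ_i,\qquad Y=J_{m-1}.$$
For a smooth function $u:\mathbb R\to\mathbb R$, put $A(t)=A_0+u(t)Y$. Solve $F'=(S+A)F$ with $F(0)=I$, and set
$$g_u=dt^2+|F(t)\,dx|^2\qquad\text{on }\mathbb R\times\mathbb R^m.$$
This metric is complete, because $t$ is $1$-Lipschitz and $g_u$ is uniformly equivalent to the Euclidean metric when $t$ is bounded.

Use the orthonormal frame given by $E_0=\partial_t$ and $E_v=F(t)^{-1}v$ for $v\in\mathbb R^m$. Its brackets are
$$[E_0,E_v]=-E_{(S+A)v},\qquad [E_v,E_w]=0.$$

For constant $u$, the metric is therefore left-invariant on a group $\mathbb R\ltimes\mathbb R^m$. A skew-symmetric map of $\mathbb R^m$ extends to a skew-symmetric derivation exactly when it commutes with $S+A$. Twisting by such a map would only multiply $F$ on the left by an orthogonal matrix, leaving the metric unchanged. Our $Y$ does not extend, and the next proposition shows at which order this becomes visible.

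**Proposition 3.1.** *Let $k=n-4$. In this frame, $T_0,\dots,T_k$ are constant and independent of $u$, and $Y\in\mathfrak g_{k-1}\setminus\mathfrak g_k$. Moreover,*
$$|T_{k+1}|^2=c_0+c_1u(t)^2, \tag{2}$$
*where the constants $c_0$ and $c_1>0$ are independent of $u$.*

*Proof.* The connection given by
$$\omega(e_0)=-A,\qquad \omega(v)=Sv\wedge e_0$$
is metric and torsion-free. Its curvature is
$$R(v,w)=-Sv\wedge Sw,\qquad R(e_0,v)=Qv\wedge e_0,\qquad Q=S^2-[A,S].$$
Since $[A,S]=\kappa_1[J_1,S]$, this is constant and independent of $u$.

Let $H_j$ be the orthogonal group of $\operatorname{span}(e_{j+3},\dots,e_m)$. We claim that for $0\le j\le k=m-3$, the tensor $T_j$ is constant, independent of $u$ and $H_j$-invariant.

This holds for $j=0$. Suppose it holds for some $j<k$. Then $J_iT_j=0$ for $i\ge j+3$, and in particular $YT_j=0$. By (1),
$$\iota_{e_0}T_{j+1}=-\sum_{i\le j+2}\kappa_iJ_iT_j,\qquad \iota_vT_{j+1}=(Sv\wedge e_0)T_j.$$
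These expressions are constant and independent of $u$. The group $H_{j+1}$ commutes with $S,J_1,\dots,J_{j+2}$, so it fixes $T_{j+1}$. This proves the claim and shows that $Y\in\mathfrak g_{k-1}$.

Define $Q_jv=(\nabla^j_{e_0,\dots,e_0}R)(e_0,v)e_0$. Then $Q_0=Q$, and $Q_{j+1}=-[A,Q_j]$ for $j<k$. By $H_j$-invariance, $Q_j$ preserves $\operatorname{span}(e_1,\dots,e_{j+2})$. Hence
$$\langle Q_0e_1,e_2\rangle=m\kappa_1,\qquad \langle Q_{j+1}e_1,e_{j+3}\rangle=-\kappa_{j+2}\langle Q_je_1,e_{j+2}\rangle.$$
So $\langle Q_ke_1,e_{m-1}\rangle\ne0$ and $[Y,Q_k]e_1=YQ_ke_1\ne0$. Therefore $YT_k\ne0$.

Finally, $u$ enters $T_{k+1}$ only through
$$\iota_{e_0}T_{k+1}=-A_0T_k-u\,YT_k.$$
Under the reflection $e_m\mapsto-e_m$, which lies in $H_k$, the first term is even and the second is odd. They are therefore orthogonal, which gives (2) with $c_1=|YT_k|^2$. ∎

For nonconstant $u$, the metric $g_u$ is thus $(n-4)$-curvature homogeneous and not locally homogeneous. Hence
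$$k(n)\ge n-3. \tag{3}$$

## 4. Compact examples: proof of Theorem B

We need periodic functions $u$ with prescribed monodromy. We first choose the constants $\kappa_i$. The next lemma is an instance of the Schwarz tridiagonal normal form.

**Lemma 4.1.** *There are $\kappa_1,\dots,\kappa_{m-1}>0$ such that $D=S+\sum_{i=1}^{m-1}\kappa_iJ_i$ satisfies $e^{2\pi D}=I$. The matrices $D$ and $Y$ generate $\mathfrak{sl}_m(\mathbb R)$.*

*Proof.* Take the $m$-dimensional space of homogeneous polynomials of degree $m-1$ in $\cos s$ and $\sin s$, with inner product
$$\langle f,h\rangle=\int_0^\infty f(s)h(s)e^{-2s}\,ds.$$
The operator $D=d/ds$ satisfies $e^{2\pi D}=I$, so it is trace-free. Integration by parts gives
$$\langle Df,h\rangle+\langle f,Dh\rangle=2\langle f,h\rangle-f(0)h(0).$$
Let $e_1$ be a unit vector orthogonal to the functions vanishing at $0$. The symmetric part of $D$ has the form $I-c\,e_1e_1^T$, and its trace is zero, so it equals $S$.

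Let $A_*$ be the skew-symmetric part of $D$. The orthogonal complement of $\operatorname{span}\{A_*^je_1:j\ge0\}$ is invariant under $A_*$ and $S$, hence under $D$. Its elements therefore vanish at $0$ with all derivatives, so it is zero. Applying Gram–Schmidt to $e_1,A_*e_1,A_*^2e_1,\dots$ gives a basis in which $A_*=\sum\kappa_iJ_i$ with all $\kappa_i>0$.

Let $\mathfrak l$ be the Lie algebra generated by $D$ and $Y$. If $J_i,\dots,J_{m-1}\in\mathfrak l$ with $i\ge2$, then $\mathfrak l$ contains
$$\Big[J_i,\Big[J_i,\;S+\sum_{j<i}\kappa_jJ_j\Big]\Big]=-\kappa_{i-1}J_{i-1}.$$
So $\mathfrak l$ contains every $J_i$, hence $\mathfrak{so}(m)$ and $S$. The trace-free symmetric matrices form an irreducible $\mathfrak{so}(m)$-module, so $\mathfrak l=\mathfrak{sl}_m(\mathbb R)$. ∎

Fix these constants, let $M_0$ be the homogeneous space with $u\equiv\kappa_{m-1}$, and put $G=SL_m(\mathbb R)$. For $w\in C^0([0,\tau])$, solve
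$$F'=(D+wY)F,\qquad F(0)=I,$$
and put $\mathcal E(w)=F(\tau)\in G$. The map $\mathcal E$ is smooth, and
$$d\mathcal E_w(h)=F(\tau)\int_0^\tau h(t)\,F(t)^{-1}YF(t)\,dt. \tag{4}$$

Call $(\tau,w)$ a *pulse* if $w(0)=w(\tau)=0$. Call it *regular* if the matrices $F(t)^{-1}YF(t)$ span $\mathfrak{sl}_m(\mathbb R)$. For a regular pulse, (4) is surjective even on functions $h$ vanishing at both ends. The following argument is of a standard type in control theory; compare [JS].

**Lemma 4.2.** *Every $L\in G$ is the endpoint of a regular pulse.*

*Proof.* By concatenation, the endpoints of pulses form a semigroup $\Sigma$. It contains $e^{tD}$ for $t>0$, hence for all real $t$ by periodicity. If $(1,w)$ is a pulse, the endpoints of $(\varepsilon,\varepsilon^{-1}w(\cdot/\varepsilon))$ tend to $e^{(\int w)Y}$ as $\varepsilon\to0$. Thus $\overline\Sigma$ contains both one-parameter groups, and $\overline\Sigma=G$ by Lemma 4.1.

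Choose a pulse for which $\mathcal W=\operatorname{span}_t\{F(t)^{-1}YF(t)\}$ has maximal dimension, and let $g_0$ be its endpoint. Appending a pulse cannot enlarge $\mathcal W$. So $\operatorname{Ad}(\sigma g_0)^{-1}Y\in\mathcal W$ for all $\sigma\in\Sigma$, and by density $\operatorname{Ad}(G)Y\subset\mathcal W$. Since $\mathfrak{sl}_m(\mathbb R)$ is simple, the pulse is regular.

It follows that $\Sigma$ contains a nonempty open set $O$. For each $g\in G$, the open set $gO^{-1}$ meets $\Sigma$, so $g\in\Sigma$. Now append to our regular pulse one with endpoint $Lg_0^{-1}$. ∎

*Proof of Theorem B.* Let $L\in SL_m(\mathbb Z)$, and take a regular pulse $(\tau,w_*)$ with endpoint $L$. Work in the Banach space of continuous $\tau$-periodic functions, in which trigonometric polynomials are dense.

Choose a finite-dimensional space $\mathcal N$ of trigonometric polynomials on which $d\mathcal E_{w_*}$ is an isomorphism. The implicit function theorem gives a neighbourhood $\mathcal O$ of $w_*$ and a smooth map $p:\mathcal O\to\mathcal N$ with $\mathcal E(w+p(w))=L$.

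Choose a trigonometric polynomial $w_0\in\mathcal O$. Let $N$ exceed the degrees of $w_0$ and of all elements of $\mathcal N$. For small $\varepsilon>0$ and $s\in(0,\varepsilon)^d$, put
$$w_s=w_0+\sum_{j=1}^ds_j\cos\frac{2\pi(N+j)t}{\tau},\qquad u_s=\kappa_{m-1}+w_s+p(w_s).$$
Each $u_s$ is a nonconstant trigonometric polynomial, and the corresponding solution satisfies $F(t+\tau)=F(t)L$. So $g_{u_s}$ descends to an analytic metric on
$$(\mathbb R\times\mathbb R^m/\mathbb Z^m)\big/\big((t,x)\sim(t+\tau,L^{-1}x)\big).$$
These quotients are all the bundles in the theorem, and $L=I$ gives $T^n$. Statements 1 and 2 follow from Proposition 3.1.

By (2), a local isometry from $g_{u_s}$ to $g_{u_{s'}}$ pulls $u_{s'}^2$ back to $u_s^2$. Near a point where $(u_s^2)'\ne0$, it therefore pulls $dt$ back to $\pm dt$. By analyticity, $u_s(t)=\pm u_{s'}(\pm t+c)$ for all $t$. The Fourier coefficients of the two functions then have equal absolute values, so $s=s'$. ∎

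## 5. A four-dimensional example

Let $\mathbb H^3=\{p:-p_0^2+p_1^2+p_2^2+p_3^2=-1,\ p_0>0\}$ be hyperbolic space.

**Proposition 5.1.** *The metric*
$$g=g_{\mathbb H^3}+\frac{dy^2}{(p_0-p_1\cos y-p_2\sin y)^2}$$
*on $\mathbb H^3\times S^1$ is complete and $1$-curvature homogeneous, but not locally homogeneous. Hence $k(4)\ge2$.*

Twisted products of this shape are a classical source of $0$-curvature homogeneous metrics; compare [Se1, Ts]. The choice of twisting function gains one order.

*Proof.* The projection to $\mathbb H^3$ is proper and $1$-Lipschitz, so $g$ is complete.

Let $\lambda(y)=(1,\cos y,\sin y,0)$, a null vector of Minkowski space, and let $\psi=-\langle p,\lambda\rangle>0$. Put
$$N=\psi\,\partial_y,\qquad \nu=\operatorname{grad}_{\mathbb H^3}\log\psi=p-\frac{\lambda}{\psi},\qquad e=\psi\,\partial_y\nu=-\lambda'+\frac{\psi_y}{\psi}\lambda.$$
These fields are orthonormal. Indeed $|\nu|=1$, so $e\perp\nu$, and $|e|=|\lambda'|=1$ because $\lambda$ is null.

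The slices $y=\text{const}$ are totally geodesic. For a field $Z$ tangent to the slices,
$$\nabla_ZN=0,\qquad \nabla_NN=\nu,\qquad \nabla_NZ=\psi\,\partial_yZ-\langle Z,\nu\rangle N. \tag{5}$$
We also obtain
$$\nabla_Z\nu=Z-\langle Z,\nu\rangle\nu,\qquad \nabla_N\nu=e-N. \tag{6}$$
The curvature is thus $-1$ along the slices, and the remaining components are given by
$$R(Z,Z')N=0,\qquad R(Z,N)N=Z-2\langle Z,\nu\rangle\nu.$$
So $R$ is a constant-coefficient tensor expression in $g,N,\nu$. By (5) and (6), $\nabla R$ is such an expression in $g,N,\nu,e$. Both are constant in any orthonormal frame beginning with $N,\nu,e$.

The Ricci eigenvalues are $1$ on $N$, $-3$ on $\nu$, and $-1$ on their orthogonal complement. Local isometries therefore preserve $\pm N$ and $\pm\nu$. By (6) they preserve $\pm e$, and hence the function $|\nabla_Ne|^2$.

With $b=\log\psi$, we have $\partial_ye=-\lambda''+b_y\lambda'+b_{yy}\lambda$. Since $|\lambda''|^2=1$ and $\langle\lambda'',\lambda\rangle=-1$,
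$$|\nabla_Ne|^2=\psi^2(1+b_y^2+2b_{yy})=\psi^2-\psi_y^2+2\psi\psi_{yy}=p_0^2-p_1^2-p_2^2=1+p_3^2.$$
This function is not constant. ∎

## 6. The chain of stabilizers

We turn to the upper bound. Let $M$ be $k$-curvature homogeneous, and fix an adapted frame. By (1), for each $X\in V$,
$$\omega(X)\text{ is constant modulo }\mathfrak g_{k-1}. \tag{7}$$

For $0\le d\le k$, put
$$U_d=\mathfrak g_{d-1}T_d\cong\mathfrak g_{d-1}/\mathfrak g_d.$$
Let $U_d^+$ be the space of tensors $f$ that are symmetric in their first $d+1$ slots and satisfy $\iota_Xf\in U_d$ for all $X$. Both $U_d$ and $U_d^+$ are $\mathfrak g_d$-invariant. We will use the identity
$$\iota_X(Bf)=B(\iota_Xf)-\iota_{BX}f. \tag{8}$$

**Lemma 6.1.**

(a) *For $0\le d<k$, we have $U_{d+1}\subset U_d^+$. In particular, $U_d=0$ implies $U_{d+1}=0$.*

(b) *If $U_k^+=0$, then $M$ is locally homogeneous.*

*Proof.* By the Ricci identity and its derivatives, permuting the derivative slots of $T_{d+1}$ changes it by a universal equivariant polynomial in $T_0,\dots,T_{d-1}$.

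(a) Let $B\in\mathfrak g_d$. It annihilates these polynomials, so $BT_{d+1}$ has the required symmetry. By (1) and (8),
$$\iota_X(BT_{j+1})=\big([B,\omega(X)]-\omega(BX)\big)T_j\qquad(j\le d).$$
The cases $j<d$ give
$$[B,\omega(X)]-\omega(BX)\in\mathfrak g_{d-1}. \tag{9}$$
The case $j=d$ then gives $\iota_X(BT_{d+1})\in U_d$.

(b) For two points in the domain of the frame, $T_{k+1}(p)-T_{k+1}(q)$ is symmetric in its derivative slots. It lies in $U_k^+$ by (1) and (7), so it vanishes. Thus $M$ is $(k+1)$-curvature homogeneous. Part (a) gives $U_{k+1}=0$, and Singer's theorem applies. ∎

A subalgebra $\mathfrak h\subset\mathfrak{so}(V)$ is the direct sum of its centre and the semisimple algebra $\mathfrak h'=[\mathfrak h,\mathfrak h]$.

**Lemma 6.2.** *Let $1\le d<k$. If $\mathfrak g_{d-1}'\subset\mathfrak g_d$, then $\mathfrak g_{d+1}=\mathfrak g_d$.*

*Proof.* Let $\mathfrak z$ be the centre of $\mathfrak g_{d-1}$. The hypothesis gives $U_d=\mathfrak zT_d$. Take $B\in\mathfrak g_d$ and put $f=BT_{d+1}\in U_d^+$.

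Since $B$ commutes with $\mathfrak z$ and annihilates $T_d$, it annihilates $U_d$. So (8) gives
$$\iota_X(Bf)=-\iota_{BX}f. \tag{10}$$
As $d\ge1$, both $f$ and $Bf$ are symmetric in their first two slots. Therefore
$$f(BX,X',\dots)=f(X,BX',\dots).$$

Let $J$ be the operator that applies $B$ in the first slot only: $(Jh)(X',\dots)=h(BX',\dots)$. The last identity says that
$$J(\iota_Xf)=\iota_{BX}f\in U_d.$$
The operator $J$ is skew-symmetric and commutes with the action of $\mathfrak z$. A product of three commuting skew-symmetric operators is skew-symmetric. Hence, for $Z_1,Z_2\in\mathfrak z$,
$$\langle JZ_1T_d,Z_2T_d\rangle=-\langle Z_2JZ_1T_d,T_d\rangle=0.$$
So $JU_d\perp U_d$, which forces $\iota_{BX}f=0$. By (10), $Bf=0$, and then $|f|^2=-\langle T_{d+1},Bf\rangle=0$. ∎

## 7. Long chains of semisimple subalgebras

For a compact Lie algebra $\mathfrak h$, let $\ell(\mathfrak h)$ be the largest $s$ for which there is a chain of semisimple subalgebras
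$$\mathfrak h\supset\mathfrak h_0\supsetneq\dots\supsetneq\mathfrak h_s=0.$$
We use the same notation for compact groups. The function $\ell$ is monotone and vanishes on abelian algebras. It also satisfies $\ell(\mathfrak a\oplus\mathfrak b)\le\ell(\mathfrak a)+\ell(\mathfrak b)$. Indeed, at each step either the intersection with $\mathfrak a$ or the projection to $\mathfrak b$ shrinks, and both are semisimple.

We use Dynkin's description of maximal subgroups, as stated in [BLS, Proposition 2.3]. Let $G$ be $SU(a)$ with $a\ge2$, $Sp(a)$ with $a\ge2$, or $SO(a)$ with $a\ge7$. Let $\mathbb C^N$ be its natural module, so that $N=2a$ for $Sp(a)$. A maximal connected subgroup of $G$ either appears in the table below or is *special*. Here special means simple, irreducible on $\mathbb C^N$, and not a full classical group of $\mathbb C^N$.

| $G$ | $b+c=a$ | Tensor products | Others |
|---|---|---|---|
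| $SU(a)$ | $S(U(b)\times U(c))$ | $SU(b)\otimes SU(c)$ | $SO(a)$; $Sp(a/2)$ for $a\ge4$ |
| $Sp(a)$ | $Sp(b)\times Sp(c)$ | $Sp(b)\otimes SO(c)$ | $U(a)$ |
| $SO(a)$ | $SO(b)\times SO(c)$ | $SO(b)\otimes SO(c)$, $Sp(b)\otimes Sp(c)$ | $U(a/2)$ |

**Lemma 7.1.** *We have*
$$\ell(\mathfrak{su}(a))\le\tfrac54a-1,\qquad \ell(\mathfrak{sp}(a))\le2a-1,\qquad \ell(\mathfrak{so}(a))\le a-2,$$
*the last for $a\ge2$. If $N\ge9$ and $\mathfrak h\subsetneq\mathfrak{so}(N)$ is semisimple and irreducible on $\mathbb R^N$, then $\ell(\mathfrak h)\le N-5$.*

*Proof.* We induct on the dimension of the group, starting from $\ell(\mathfrak{su}(2))=1$. The usual isomorphisms cover $\mathfrak{so}(a)$ for $a\le6$. For simple $G$, we have $\ell(G)=1+\max\ell(H)$, the maximum being over maximal connected subgroups $H$.

The maximal connected subgroups of $G_2$ have types $A_2,A_1^2,A_1$, so $\ell(G_2)\le3$. For $F_4,E_6,E_7,E_8$, all chains of closed connected subgroups have length at most $11,13,17,20$, respectively [BLS, Theorem 1].

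For a special subgroup $H$, the standard lower bounds for $N$ are as follows; compare [BLS, §3].

| Type of $H$ | Lower bound for $N$ |
|---|---|
| $SU(2),SU(3),SU(4),Sp(2)$ | $4,\ 6,\ 10,\ 10$ |
| $SU(b)$, $b\ge5$ | $b(b-1)/2$ |
| $Sp(b)$, $b\ge3$ | $2b^2-b-1$ |
| $SO(7)$ | $21$, except for the spin module, where $N=8$ |
| $SO(b)$, $9\le b\le14$ | $2^{\lfloor(b-1)/2\rfloor}$ |
| $SO(b)$, $b=8$ or $b\ge15$ | $b(b-1)/2$ |
| $G_2,F_4,E_6,E_7,E_8$ | $7,\ 26,\ 27,\ 56,\ 248$ |

Since $\ell$ is an integer, induction gives $\ell(H)\le N/2$ in every case except the spin module of $Spin(7)$, where $\ell(H)\le5$. Subadditivity also gives $\ell(H)\le N/2$ for the tensor product subgroups of $Sp(a)$ and $SO(a)$.

These bounds, and subadditivity for the other entries of the first table, give $\ell(H)\le\frac54a-2$, $2a-2$ and $a-3$ for the three types of $G$. This completes the induction.

For the last assertion, $\mathfrak h$ lies in the Lie algebra of an irreducible maximal connected subgroup. That subgroup is special, a tensor product, or $U(N/2)$. So $\ell(\mathfrak h)$ is at most $\lfloor N/2\rfloor$ or $\lfloor5N/8\rfloor-1$. Both numbers are at most $N-5$ for $N\ge9$. ∎

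**Lemma 7.2.** *Let $n\ge4$, and let $0\ne\mathfrak h\subsetneq\mathfrak{so}(n)$ be semisimple with $\ell(\mathfrak h)\ge n-4$. Then one of the following holds.*

1. *$\mathfrak h$ is the standard $\mathfrak{so}(n-1)$, or $\mathfrak{so}(a)\oplus\mathfrak{so}(n-a)$ with $3\le a\le n-3$.*
2. *$n\ge5$ and $\mathfrak h$ is the standard $\mathfrak{so}(n-2)$.*
3. *$n\in\{4,6,7,8\}$ and the group of $\mathfrak h$ is transitive on the unit sphere.*
4. *$n=9$ and $\mathfrak h=\mathfrak{spin}(7)$ acts on $\mathbb R^8\oplus\mathbb R$.*
5. *$n=5$, and $\mathfrak h$ is the irreducible $\mathfrak{so}(3)$ or is $\mathfrak{su}(2)$ acting on $\mathbb C^2\oplus\mathbb R$.*

*Proof.* Split $\mathbb R^n$ into irreducible summands $V_i$, and put $\delta_i=\dim V_i-\ell(\mathfrak h|_{V_i})$. Subadditivity gives $\sum\delta_i\le4$.

A trivial summand has $\delta_i=1$. If $\mathfrak h|_{V_i}=\mathfrak{so}(V_i)\neq0$, then $\delta_i\ge2$. Any other summand has $\delta_i\ge3$, and must have dimension at most $8$ by Lemma 7.1.

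The proper irreducible semisimple subalgebras in these dimensions are listed below, with lower bounds for $\delta$ in brackets.

- Dimension 4: $\mathfrak{su}(2)$ [3].
- Dimension 5: $\mathfrak{so}(3)$ [4].
- Dimension 6: $\mathfrak{su}(3)$ [4].
- Dimension 7: $\operatorname{Lie}(G_2)$ [4] and $\mathfrak{so}(3)$ [6].
- Dimension 8: $\mathfrak{spin}(7)$ [3], $\mathfrak{su}(4)$ [4], $\mathfrak{sp}(2)\oplus\mathfrak{sp}(1)$ [4], $\mathfrak{sp}(2)$ [5], $\mathfrak{su}(3)$ [6], $\mathfrak{su}(2)^2$ [6] and $\mathfrak{su}(2)$ [7].

The combinations with $\sum\delta_i\le4$ give the stated list. When there are two nontrivial summands, $\mathfrak h$ is all of $\mathfrak{so}(a)\oplus\mathfrak{so}(n-a)$, because a proper semisimple subalgebra has $\ell\le n-5$. ∎

## 8. Curvature tensors with large stabilizer

Tsukada [Ts] studied curvature homogeneous spaces with the stabilizers in cases 1–3 above. We prove directly what we need for cases 1 and 2.

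**Lemma 8.1.** *Let $M$ be $2$-curvature homogeneous.*

(a) *If $\mathfrak g_0'$ is as in case 1 of Lemma 7.2, then $\nabla R=0$.*

(b) *If $\mathfrak g_0'$ is as in case 2, then $\mathfrak g_0'\subset\mathfrak g_1$.*

*Proof.* Write $V=P\oplus W$, where $\dim W\ge3$ and $\mathfrak{so}(W)$ is one of the displayed factors of $\mathfrak g_0'$. Indices $a,b$ refer to $P$, and $i,j,l$ to $W$.

The only $SO(W)$-invariant tensors on $W$ of order $1$, $2$ or $3$ are multiples of the metric and, if $\dim W=3$, of the volume form. The first Bianchi identity excludes the volume form. So, after a constant rotation of $P$, the curvature forms in the adapted coframe are
$$\Omega_{AB}=K_{AB}\,\theta_A\wedge\theta_B,\qquad K_{ij}=c,\quad K_{ia}=\beta_a,\quad K_{ab}=K.$$
Put $\gamma_a=\beta_a-c$. Our conventions are $d\theta=-\omega\wedge\theta$ and $\Omega=d\omega+\omega\wedge\omega$. The second Bianchi identity reads
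$$\sum_{C\ne A,B}(K_{BC}-K_{AB})\,\omega_{AC}\wedge\theta_C\wedge\theta_B=\sum_{C\ne A,B}(K_{AC}-K_{AB})\,\omega_{BC}\wedge\theta_C\wedge\theta_A. \tag{11}$$

For $(A,B)=(i,j)$, it says that $\psi_i=\sum_a\gamma_a\omega_{ia}\wedge\theta_a$ satisfies $\psi_i\wedge\theta_j=\psi_j\wedge\theta_i$. Hence the $\Lambda^2P$ part of $\psi_i$ vanishes, and we can write $\psi_i=\sum_a\theta_a\wedge\psi_{ia}$ with $\psi_{ia}\in W^*$.

For fixed $a$, we get $\psi_{ia}\in\operatorname{span}(\theta_i,\theta_j)$ for every $j\ne i$. Thus $\psi_{ia}=\lambda_i\theta_i$, with $\lambda_i=-\lambda_j$ for $i\ne j$. Since $\dim W\ge3$, all $\lambda_i$ vanish. Therefore
$$\sum_a\gamma_a\,\omega_{ia}\wedge\theta_a=0. \tag{12}$$

**(a)** Here all $\gamma_a$ are equal. The curvature is not constant, so we may assume $\gamma_a\ne0$, exchanging $P$ and $W$ if necessary when $\dim P\geq 3$. Then $\sum_a\omega_{ia}\wedge\theta_a=0$.

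Equation (11) for $(a,i)$ now gives $(\sum_j\omega_{ja}\wedge\theta_j)\wedge\theta_i=0$ for all $i$, so $\sum_j\omega_{ja}\wedge\theta_j=0$. By Cartan's lemma, $\omega_{ia}\in P^*\cap W^*=0$. Thus $\omega$ takes values in $\mathfrak g_0$, and $\nabla R=0$.

**(b)** Now $\dim P=2$ and $\mathfrak g_0\subset\mathfrak{so}(P)\oplus\mathfrak{so}(W)$. Write
$$\omega_{ia}=\sum_bh^i_{ab}\theta_b+\sum_j\mu^a_{ij}\theta_j,\qquad \omega_{12}=s_1\theta_1+s_2\theta_2+\sum_it_i\theta_i.$$
By (7), the coefficients $h^i_{ab}$ and $\mu^a_{ij}$ are constant. Regard $h_{ab}$ and $t$ as vectors in $W$.

Equation (11) for $(1,i)$ is
$$\Big[(\gamma_2-\gamma_1)\omega_{12}\wedge\theta_2+\gamma_1\sum_j\omega_{j1}\wedge\theta_j\Big]\wedge\theta_i=(K-\beta_1)\,\omega_{i2}\wedge\theta_2\wedge\theta_1.$$
Compare coefficients in this equation, in its analogue for $(2,i)$, in (11) for $(1,2)$, and in (12). This gives
$$
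\begin{gathered}
\gamma_a\mu^a=0,\qquad \gamma_ah_{aa}=0,\qquad \gamma_1h_{12}=\gamma_2h_{21}=(\gamma_2-\gamma_1)t,\\
(K-\beta_1)\mu^2=(\gamma_1-\gamma_2)s_1I,\qquad (K-\beta_2)\mu^1=(\gamma_1-\gamma_2)s_2I,\\
(K-\beta_2)h_{11}+(K-\beta_1)h_{22}=0.
\end{gathered}\tag{13}
$$

We will show that $h=0$, that each matrix $\mu^a$ is scalar, and that either $t=0$ or $\gamma_1=\gamma_2$. In the latter case $\mathfrak{so}(P)\subset\mathfrak g_0$. It follows that $\omega$ is $\mathfrak{so}(W)$-equivariant modulo $\mathfrak g_0$, and (1) gives (b).

*Case I: $\gamma_1\gamma_2\ne0$.* By (13), $\omega_{i1}=h^i_{12}\theta_2$ and $\omega_{i2}=h^i_{21}\theta_1$. Evaluating $\Omega_{i1}$ on $(e_j,e_1)$ gives
$$\beta_1\delta_{ij}=h^i_{12}x_j+h^i_{21}y_j$$
for some vectors $x,y$. The right side has rank at most $2$, so $\beta_1=0$. Likewise $\beta_2=0$. Hence $\gamma_1=\gamma_2$, and $h=0$ by (13).

*Case II: exactly one $\gamma_a$ vanishes, say $\gamma_1$.* We have $K\ne\beta_2$, since otherwise $R$ would be $\mathfrak{so}(n-1)$-invariant. Then (13) gives
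$$\omega_{i2}=0,\qquad \omega_{i1}=v_i\theta_2+\rho\,\theta_i,\qquad \omega_{12}=s\,\theta_2, \tag{14}$$
with $v$ and $\rho$ constant. It remains to show that $v=0$.

*Case III: $\gamma_1=\gamma_2=0$.* Here $K\ne c$. By (13), $\mu^a=0$ and the $2\times2$ matrices $h^i$ are trace-free. Computing $\sum_a\Omega_{ia}(e_j,e_a)$ gives
$$\operatorname{tr}(h^ih^j)=-2c\,\delta_{ij}.$$
The trace form on $\mathfrak{sl}_2(\mathbb R)$ has signature $(2,1)$, and $\dim W\ge3$. So $c=0$ and all $h^i$ are multiples of one nilpotent matrix.

After a constant rotation of $P$, we have $\omega_{i2}=0$ and $\omega_{i1}=v_i\theta_2$. If $v\ne0$, then $0=\Omega_{i2}=\omega_{i1}\wedge\omega_{12}$ shows that (14) holds with $\rho=0$ and some function $s$. Again it remains to show that $v=0$.

*Excluding (14) with $v\ne0$.* We have $d\theta_2=s\,\theta_2\wedge\theta_1$. Put $\pi_i=\sum_j\omega_{ij}v_j$, so that $\sum v_i\pi_i=0$. The structure equations give
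$$c\,\theta_i\wedge\theta_1=\Omega_{i1}=\pi_i\wedge\theta_2+(s-\rho)v_i\,\theta_2\wedge\theta_1-\rho^2\theta_i\wedge\theta_1.$$
Reducing modulo $\theta_2$ gives $c=-\rho^2$. Contracting with $v$ then gives $s=\rho$. Hence $\pi_i=z_i\theta_2$ for some $z\perp v$.

If $\rho=0$, then $c=\beta_1=0$, and (14) gives $\Omega_{12}=\Omega_{i2}=0$. So $R=0$, which is excluded. Thus $\rho\ne0$, we are in Case II, and $\mathfrak g_0=\mathfrak{so}(W)$.

For $B\in\mathfrak g_1$, (9) gives $0=[B,\omega(e_2)]e_1=Bv$. By (7), $z$ is therefore constant. Now evaluate
$$\sum_j\Omega_{ij}v_j=d\pi_i+\sum_l\omega_{il}\wedge\pi_l+\omega_{i1}\wedge\sum_j\omega_{1j}v_j$$
on $(x,e_2)$ with $x\in W$. We obtain
$$\sum_l\omega_{il}(x)z_l=\rho\big(|v|^2x_i-\langle v,x\rangle v_i\big).$$
Contracting with $z$ gives $\rho|v|^2\langle z,x\rangle=0$ for all $x$, so $z=0$. Taking $0\ne x\perp v$ is then a contradiction. ∎

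## 9. Proofs of Theorem A and Corollary C

The lower bound in Theorem A follows from (3) and Proposition 5.1.

For the upper bound, let $k=\max\{2,n-3\}$ and let $M^n$ be $k$-curvature homogeneous. By Singer's theorem we may assume that $\mathfrak g_{k-1}\ne\mathfrak g_k$. Then $U_0,\dots,U_k$ are all nonzero, by Lemma 6.1(a). Lemma 6.2 gives
$$\mathfrak{so}(n)\supsetneq\mathfrak g_0'\supsetneq\mathfrak g_1'\supsetneq\dots\supsetneq\mathfrak g_{k-1}',\qquad \mathfrak g_0'\not\subset\mathfrak g_1.$$
In particular $\nabla R\ne0$ and $\ell(\mathfrak g_0')\ge\max\{1,n-4\}$. We go through the cases of Lemma 7.2 for $\mathfrak h=\mathfrak g_0'$.

**Cases 1 and 2** are excluded by Lemma 8.1.

**Case 3.** The eigenvalues of the Jacobi operator $R(\cdot,X)X$ are constant on the unit tangent bundle, so $M$ is an Osserman manifold. Such a manifold is flat or locally rank-one symmetric, by [Ch] for $n=4,6,7$ and by [Ni] for $n=8$. This contradicts $\nabla R\ne0$.

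**Case 4.** The group $Spin(7)\subset SO(8)$ contains $-I$ and is transitive on unit vectors and on $2$-planes. Every curvature tensor on $\mathbb R^8\oplus\mathbb R$ that it fixes is therefore $SO(8)$-invariant. So this case does not occur.

**Case 5.** Here $n=5$ and $k=2$. The algebra $\mathfrak g_0$ is $\mathfrak{so}(3)$, $\mathfrak{su}(2)$ or $\mathfrak u(2)$, and $\mathfrak g_1$ is abelian. We show that $M$ is locally homogeneous.

*Step 1: $U_1$ contains no nonzero tensor $\xi\otimes w$ with $\xi\in V^*$.* Suppose it does, with $|\xi|=1$. Then $w\in U_0$, so $w=ZR$ for some $Z\in\mathfrak{so}(5)$.

Elements of $U_1$ satisfy the second Bianchi identity. Hence $w$, viewed as an operator on $\Lambda^2V$, vanishes on $\Lambda^2(\xi^\perp)$. It is therefore determined by the symmetric form $q=w(\cdot,\xi,\xi,\cdot)$, and
$$\operatorname{Ric}(w)=q+(\operatorname{tr}q)\,\xi\otimes\xi.$$
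Since $\operatorname{Ric}(w)=Z\operatorname{Ric}$ is trace-free, we conclude that
$$Z\operatorname{Ric}=q\ne0,\qquad q(\xi,\cdot)=0.$$
This is impossible for the irreducible $\mathfrak{so}(3)$, where $R$ is Einstein.

In the other case, write $V=W\oplus\mathbb R\eta$ with $\eta$ a unit vector and $\mathfrak{su}(2)=\Lambda^2_-W$. By Schur's lemma, $R$ acts as a scalar $c$ on $\Lambda^2_-W$ and as a scalar $\beta$ on $\eta\wedge W$. The first Bianchi identity gives trace $3c$ on $\Lambda^2_+W$. So the Ricci eigenvalues are $4\beta$ on $\eta$ and $\beta+3c$ on $W$. With $x=Z\eta$, we get
$$q=3(\beta-c)(x\otimes\eta+\eta\otimes x).$$
Hence $\beta\ne c$, $x\ne0$ and $\xi\perp x,\eta$.

Choose $0\ne y\in W$ orthogonal to $x$ and $\xi$. Then $w(\eta\wedge y)=0$, so for every $\sigma\in\Lambda^2_-W$,
$$0=\langle[Z,R]\sigma,\eta\wedge y\rangle=(\beta-c)\langle\sigma,x\wedge y\rangle.$$
But a nonzero decomposable $2$-vector has a nonzero anti-self-dual part. This contradiction proves Step 1.

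It follows that for nonzero $f$ in $U_1^+$ or $U_2^+$, the map $X\mapsto\iota_Xf$ has rank at least $2$. Otherwise symmetry would give $f=\xi\otimes\dots\otimes\xi\otimes w$, and contraction would put $\xi\otimes w$ in $U_1$.

*Step 2: $\dim U_2=1$.* Otherwise $\mathfrak g_0=\mathfrak u(2)$, $\dim\mathfrak g_1=2$ and $\dim U_1=\dim U_2=2$. For each nonzero $f\in U_1^+$, the map $X\mapsto\iota_Xf$ is then onto $U_1$.

Fix $X_0$ with $\iota_{X_0}U_1\ne0$. By symmetry, $\iota_{X_0}f\ne0$ for each such $f$. So $\iota_{X_0}$ embeds $U_1^+$ in $U_1$, and $U_2=U_1^+$ by dimension. In particular, $U_2=\mathfrak g_1T_2$ is $\mathfrak g_1$-invariant.

Since $\mathfrak g_1$ is abelian, the argument with three commuting operators in Lemma 6.2 gives $\mathfrak g_1U_2\perp U_2$. Thus $B^2T_2=0$, and hence $BT_2=0$, for all $B\in\mathfrak g_1$. This contradicts $U_2\ne0$.

By the rank bound and Step 2, $U_2^+=0$. Lemma 6.1(b) shows that $M$ is locally homogeneous. This proves Theorem A. ∎

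*Proof of Corollary C.* For $n\ge6$, Case 5 does not arise. The argument therefore shows that $\mathfrak g_{n-4}=\mathfrak g_{n-3}$ on every locally homogeneous $n$-manifold. For $M_0$, Proposition 3.1 gives $\mathfrak g_{n-5}\ne\mathfrak g_{n-4}$, and all earlier inclusions are strict by Lemma 6.1(a). ∎
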